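\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box $\medskip}

\begin{document}

\title{Hyperbolic complements of degree $n+o(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complement of a generic hypersurface of degree at most $2n$ in $\mathbb{P}^{n}$ is not hyperbolic, and neither is the complement of any $2n$ hyperplanes. We show that the degree $2n+1$ of the logarithmic Kobayashi conjecture is nevertheless not necessary for hyperbolicity. We construct simple normal crossing divisors of degree $n+o(n)$, defined over $\mathbb{Q}$, whose complements are Kobayashi hyperbolic. This is asymptotically optimal, since the degree must be at least $n+2$. A simpler construction gives examples of degree at most $2n$ for every $n\geq 109$.
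\end{abstract}

\section{Introduction}

Recall that a complex manifold is called hyperbolic when its Kobayashi pseudodistance separates points (see \cite{Ko98}). For complements of hypersurfaces, the guiding problem goes back to Kobayashi \cite{Ko70}:

\begin{conjecture}
\label{c1}If $D\subset \mathbb{P}^{n}$, $n\geq 2$, is a generic hypersurface of degree $d\geq 2n+1$, then $\mathbb{P}^{n}\backslash D$ is hyperbolic.
\end{conjecture}

Much is now known about it. In the plane, Rousseau \cite{Rou} treated very generic curves of degree $d\geq 14$ by means of vector fields on logarithmic jet spaces, and reached lower degrees for curves with two components. Brotbek and Deng \cite{BD} proved the conjecture in every dimension for large $d$. Recently Guo, Hou and Xie obtained the bound $2n+1$ for generic plane curves \cite{GHX2}, and for almost every hypersurface when $n$ is large \cite{GHX1}. The introduction of \cite{GHX3} reports the latter result in every dimension.

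Here we ask how small the degree of a hypersurface with hyperbolic complement can be. Denote this least degree by $\mu (n)$. The complement of $2n+1$ hyperplanes in general position is hyperbolic (see \cite{Gr}), so $\mu (n)\leq 2n+1$. Two classical results suggest equality. Zaidenberg \cite{Za} showed that a generic hypersurface of degree $2n$ is met by some line in only two points, so that its complement contains $\mathbb{C}^{\ast }$. Snurnitsyn \cite{Sn} showed that the complement of $2n$ hyperplanes is never hyperbolic, however special their position. To our knowledge, no hyperbolic complement of degree less than $2n+1$ has been found before.

It turns out that about half of this degree is enough.

\begin{theorem}
\label{t1}For $n$ large enough and every integer
\begin{equation*}
d\geq n+50\,n\sqrt{\frac{\log \log n}{\log n}},
\end{equation*}
there is a simple normal crossing divisor $D\subset \mathbb{P}^{n}$ of degree $d$, defined over $\mathbb{Q}$, such that $\mathbb{P}^{n}\backslash D$ is Kobayashi hyperbolic. No hypersurface of degree $d\leq n+1$ has a hyperbolic complement. In particular
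\begin{equation*}
\lim_{n\rightarrow \infty }\frac{\mu (n)}{n}=1.
\end{equation*}
\end{theorem}

So, to first order, hyperbolic complements appear as soon as $K_{\mathbb{P}^{n}}+D$ is ample. The relative error in theorem \ref{t1} decreases slowly, and the next result is more useful in moderate dimension.

\begin{theorem}
\label{t2}For every $n\geq 2$ and every integer $d\geq \lfloor 3n/2\rfloor +5\lceil \sqrt{n}\,\rceil $, there is a simple normal crossing divisor $D\subset \mathbb{P}^{n}$ of degree $d$, defined over $\mathbb{Q}$, such that $\mathbb{P}^{n}\backslash D$ is Kobayashi hyperbolic. In particular $\mu (n)\leq 2n$ for all $n\geq 109$.
\end{theorem}

The same divisors give affine and arithmetic examples.

\begin{corollary}
\label{cor}For every pair $(n,d)$ for which theorem \ref{t1} or \ref{t2} provides a divisor, there is a form $F\in \mathbb{Z}[Z_{0},\dots ,Z_{n}]$ of degree $d$ such that:

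(a) the hypersurface $(F=1)\subset \mathbb{C}^{n+1}$ is smooth, irreducible and hyperbolic;

(b) for every finitely generated ring $\mathcal{O}\subset \mathbb{C}$, there are, up to units, only finitely many $x\in \mathcal{O}^{n+1}$ with $F(x)\in \mathcal{O}^{\times }$.
\end{corollary}

Our divisors have $n+3$ components, namely the coordinate hyperplanes and two smooth hypersurfaces. When $d\leq 2n$ they are necessarily special, since a generic divisor with components of the same degrees has a non-hyperbolic complement (remark \ref{rgen}). We do not know whether $D$ can be taken smooth or irreducible, nor the true order of $\mu (n)-n$.

The proofs have two parts.

The first one is combinatorial. We need a polynomial of degree $o(n)$ which has a zero on every translate of a one-parameter subgroup of $(\mathbb{C}^{\ast })^{n}$. A generic polynomial of degree about $n/K$ does this for the translates of degree larger than $K$. For the others the dimension count points the wrong way, and we use a sparse polynomial in which some monomials cannot cancel. Special sets of monomials were used to construct hyperbolic hypersurfaces of high degree by Masuda and Noguchi \cite{MN}. We keep the degree small by reading the exponents off the tangent lines to a family of parabolas. This use of convexity is in the spirit of Behrend \cite{Be}, and related configurations of tangent lines occur in the construction of Nikodym sets \cite{HPVZ}.

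The second one passes from the absence of such translates to hyperbolicity. This principle goes back to Bloch \cite{Bl} and Cartan \cite{Ca}, and Yamanoi \cite{Ya} has established it for subvarieties of semi-abelian varieties. We include a short proof of the case we need, following Cartan's use of Wronskians.

\section{Orbits in the torus}

In this section we fix the terminology. Let $Z_{0},\dots ,Z_{n}$ be homogeneous coordinates on $\mathbb{P}^{n}$, $n\geq 2$, let $z_{i}=Z_{i}/Z_{0}$, and let
\begin{equation*}
\mathbb{T}=(\mathbb{C}^{\ast })^{n}=\mathbb{P}^{n}\backslash (Z_{0}\cdots Z_{n}=0).
\end{equation*}
A \emph{direction} is a primitive vector $w\in \mathbb{Z}^{n}$. The \emph{orbit} of direction $w$ through $x\in \mathbb{T}$ is the curve
\begin{equation*}
t\in \mathbb{C}^{\ast }\longmapsto t^{w}x=(t^{w_{1}}x_{1},\dots ,t^{w_{n}}x_{n}).
\end{equation*}
We put $w_{0}=0$ and call
\begin{equation*}
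h(w)=\max_{0\leq i\leq n}w_{i}-\min_{0\leq i\leq n}w_{i}
\end{equation*}
the \emph{degree} of the direction, or of the orbit. Note that $|w_{i}|\leq h(w)$ for all $i$.

The \emph{weight} of a monomial $z^{\alpha }$ is $w(z^{\alpha })=\alpha \cdot w$. For a polynomial $P=\sum c_{\alpha }z^{\alpha }$ we have
\begin{equation}
P(t^{w}x)=\sum_{j\in \mathbb{Z}}\Big(\sum_{\alpha \cdot w=j}c_{\alpha }x^{\alpha }\Big)t^{j}.  \label{eexp}
\end{equation}
We say that $P$ \emph{meets} the orbit if (\ref{eexp}) vanishes at some $t\in \mathbb{C}^{\ast }$. It is allowed to vanish identically. Thus $P$ fails to meet the orbit if and only if exactly one of the inner sums is nonzero.

A member of a finite set of monomials is \emph{isolated} for $w$ if no other member has the same weight. An isolated monomial with a nonzero coefficient gives a nonzero inner sum at every $x\in \mathbb{T}$. This proves the following.

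\begin{lemma}
\label{liso}If two of the monomials occurring in $P$ are isolated for $w$, then $P$ meets every orbit of direction $w$.
\end{lemma}

Let $K,e\geq 1$ be integers. A set of monomials will be called \emph{$K$-separating of degree $e$} if:

(i) it consists of $1,z_{1}^{e},\dots ,z_{n}^{e}$ and of monomials of degree strictly between $0$ and $e$;

(ii) for every direction $w$ with $h(w)\leq K$, at least two of its members are isolated.

\noindent The only purpose of (i) is to obtain normal crossings at the end.

\section{Polynomials meeting all orbits}

\subsection{Orbits of large degree}

These are handled by a dimension count.

\begin{lemma}
\label{lgen}Let $e'\geq K\geq 1$ be integers with $(K+1)(e'-K+1)\geq n+1$. Let $E$ be the space of polynomials of degree at most $e'$ in $z_{1},\dots ,z_{n}$. Then every $P$ in a nonempty Zariski open subset of $E$ meets all orbits of degree larger than $K$.
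\end{lemma}

\begin{proof}
Let $w$ be a direction of degree $h>K$. We first check that the monomials of $E$ have at least $n+1$ different weights. These weights are the sums of $e'$ elements of $W=\{w_{0},\dots ,w_{n}\}$, repetitions being allowed. Translating $W$ does not change their number. So we may suppose that $W$ contains $0$ and $h$, and that it generates $\mathbb{Z}$.

Let $W_{j}\subset \mathbb{Z}/h$ be the set of residues of sums of $j$ elements of $W$. Then $W_{j}\subset W_{j+1}$. If equality holds, $W_{j}$ is stable under addition of $W$ and is therefore all of $\mathbb{Z}/h$. Since $h\geq K+1$, there are thus $K+1$ sums of $K$ elements of $W$ which are distinct modulo $h$. Adding $0,h,\dots ,(e'-K)h$ to each of them gives $(K+1)(e'-K+1)\geq n+1$ different sums of $e'$ elements.

So $w$ partitions the monomials of $E$, according to their weight, into at least $n+1$ classes. Only finitely many partitions arise in this way. Fix one of them, a direction $w$ inducing it, and $n$ of its classes $A_{1},\dots ,A_{n}$. Consider
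\begin{equation*}
Y=\Big\{(x,P)\in \mathbb{T}\times E\ :\ \sum_{z^{\alpha }\in A_{i}}c_{\alpha }x^{\alpha }=0\text{ for }1\leq i\leq n\Big\}.
\end{equation*}
For each $x$ these are $n$ independent linear conditions on $P$. Hence $\dim Y=\dim E$. On the other hand $Y$ is stable under $(x,P)\mapsto (t^{w}x,P)$, so no fiber of $Y\rightarrow E$ has an isolated point. It follows that the image of $Y$ is not Zariski dense in $E$.

If $P$ fails to meet an orbit of degree larger than $K$, then all the inner sums in (\ref{eexp}) but one vanish. So $P$ lies in one of these finitely many images.
\end{proof}

\subsection{Orbits of degree one}

The case of lines shows the mechanism in its simplest form. Throughout, a \emph{block} is an ordered, possibly empty, set of variables taken from $z_{1},\dots ,z_{n}$. It is \emph{active} for $w$ if one of its variables has nonzero weight.

\begin{proposition}
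\label{pline}Let $k=\lceil \sqrt{n}\,\rceil $. There is a $1$-separating set of degree $5k-2$.
\end{proposition}

\begin{proof}
Split the variables into $k$ blocks of size at most $k$, numbered $\beta =0,\dots ,k-1$. To the block $(y_{1},\dots ,y_{r})$ with number $\beta $ attach the monomials
\begin{equation*}
y_{1}\cdots y_{i-1}\,y_{i}^{k+\beta }\quad \text{and}\quad y_{1}\cdots y_{i-1}\,y_{i}^{3k-1+\beta },\qquad 1\leq i\leq r,
\end{equation*}
which we call of the first and of the second kind. Their degrees are at most $5k-3$. Add $1,z_{1}^{e},\dots ,z_{n}^{e}$ with $e=5k-2$.

Let $h(w)=1$. Changing the sign of $w$ does not affect which monomials are isolated, so we may assume $w\in \{0,1\}^{n}$. The added monomials have weight $0$ or $5k-2$. An attached monomial with $w(y_{i})=0$ has weight at most $k-1$. If $w(y_{i})=1$, its weight lies in $[k+\beta ,3k-2]$ for the first kind and in $[3k-1+\beta ,5k-3]$ for the second kind. The left endpoint is attained exactly when $y_{i}$ is the first variable of nonzero weight in its block.

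Let $\beta _{0}$ be the smallest number of an active block. Then each of the weights $k+\beta _{0}$ and $3k-1+\beta _{0}$ is attained exactly once.
\end{proof}

\subsection{Orbits of bounded degree}

In the previous proof one exponent serves a whole block, and this is the source of the saving. The factor $y_{1}\cdots y_{i-1}$ moves the competing monomials to larger weights. When $w$ has entries of both signs, they can move either way, and an ordering of the exponents by size is of no use. We therefore view the exponents as points of a plane, ordered by a convex function, and move the competitors along tangent lines to its level curves. Both ways then lead to the same side of the level curve.

Let $R\geq 1$ be an integer. For integers $a,\ell $ put
\begin{equation*}
\sigma (a,\ell )=a+2R(a^{2}+\ell ),\qquad q(a)=1+4Ra.
\end{equation*}
These numbers encode the point $(a,a^{2}+\ell )$ of a parabola and the tangent vector $(1,2a)$. For $0\leq a<R$ and $0\leq \ell <R^{2}$ we have
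\begin{equation}
0\leq \sigma (a,\ell )<4R^{3},\qquad 0<q(a)<4R^{2}.  \label{esize}
\end{equation}

\begin{lemma}
\label{lpar}Let $a,a',\ell ,\ell ',v$ be integers with $0\leq a,a'<R$, $\ell '\leq \ell $ and $|v|<R$. If
\begin{equation*}
\sigma (a,\ell )=\sigma (a',\ell ')+v\,q(a'),
\end{equation*}
then $v=0$ and $(a',\ell ')=(a,\ell )$.
\end{lemma}

\begin{proof}
The right-hand side equals $\sigma (a'+v,\ell '-v^{2})$. Hence $a\equiv a'+v$ modulo $2R$. As $|a-a'-v|<2R$, we get $a=a'+v$, and then $\ell =\ell '-v^{2}$. Since $\ell '\leq \ell $, this forces $v=0$.
\end{proof}

\begin{proposition}
\label{pmain}Let $K,k,R$ be positive integers such that
\begin{equation*}
2\cdot K!\ \text{divides}\ R,\qquad (K+1)^{k}\leq R,\qquad kR^{3}\geq 2n.
\end{equation*}
Then there is a $K$-separating set of degree $e=(12K+8)R^{3}$.
\end{proposition}

\begin{proof}
Put $S=12KR^{3}$, so that $e=S+8R^{3}$. Split the variables into $R^{3}/2$ blocks of size at most $k$, indexed by the pairs $(p,\ell )$ with $0\leq p<R/2$ and $0\leq \ell <R^{2}$. To the block $(y_{1},\dots ,y_{r})$ of index $(p,\ell )$ attach the monomials
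\begin{equation*}
M_{a,\ell ,i}=y_{i}^{\,S+\sigma (a,\ell )}\prod_{j<i}y_{j}^{\,q(a)(K+1)^{j-1}},\qquad a\in \{2p,2p+1\},\quad 1\leq i\leq r.
\end{equation*}
The pair $(a,\ell )$ determines the block. By (\ref{esize}) and $(K+1)^{k}\leq R$, these monomials have degree less than $S+8R^{3}=e$. Add $1,z_{1}^{e},\dots ,z_{n}^{e}$.

Let $w$ be a direction with $h(w)\leq K$. Then
\begin{equation}
w(M_{a,\ell ,i})=w(y_{i})\big(S+\sigma (a,\ell )\big)+u\,q(a),\qquad u=\sum_{j<i}(K+1)^{j-1}w(y_{j}).  \label{eweight}
\end{equation}
As $|w(y_{j})|\leq K$, we have $|u|\leq (K+1)^{i-1}-1<R$. For the same reason, the last nonzero term of $u$ is larger in absolute value than the sum of the preceding ones. Therefore
\begin{equation}
u=0\quad \Longleftrightarrow \quad w(y_{1})=\dots =w(y_{i-1})=0.  \label{eu}
\end{equation}

Among the active blocks choose one, of index $(p,\ell )$, with $\ell $ maximal. Let $y_{i}$ be its first variable of nonzero weight, and put $c=w(y_{i})$. We claim that $M_{a,\ell ,i}$ is isolated for both $a=2p$ and $a=2p+1$. These two monomials are different, so the claim implies the proposition.

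The weight of $M_{a,\ell ,i}$ is
\begin{equation*}
\omega =cS+c\,\sigma (a,\ell ),\qquad \text{with }|\omega -cS|<4KR^{3}.
\end{equation*}
Let $M'$ be a member of our set with weight $\omega $. Define an integer $c'$ as follows: $c'=0$ if $M'=1$; $c'=w_{j}$ if $M'=z_{j}^{e}$; and if $M'=M_{a',\ell ',i'}$, then $c'$ is the weight of the $i'$-th variable of its block. In all cases $|w(M')-c'S|\leq 8KR^{3}$, by (\ref{esize}) and (\ref{eweight}) in the last one. Hence $|c-c'|S<12KR^{3}=S$, that is,
\begin{equation*}
c'=c\neq 0.
\end{equation*}
This excludes $M'=1$. It also excludes $M'=z_{j}^{e}$, which would give $\sigma (a,\ell )=8R^{3}$.

So $M'=M_{a',\ell ',i'}$. Its block is active, whence $\ell '\leq \ell $. If $u'$ denotes the corresponding sum in (\ref{eweight}), then
\begin{equation*}
c\,\big(\sigma (a,\ell )-\sigma (a',\ell ')\big)=u'q(a').
\end{equation*}
Now $c$ divides $R$ and $q(a')\equiv 1$ modulo $R$. So $c$ is prime to $q(a')$, and $v=u'/c$ is an integer with $|v|<R$. Lemma \ref{lpar} gives $(a',\ell ')=(a,\ell )$ and $u'=0$. By (\ref{eu}) and $c'\neq 0$, the $i'$-th variable is then the first one of nonzero weight in the chosen block. Thus $i'=i$ and $M'=M_{a,\ell ,i}$.
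\end{proof}

\section{Wronskians and hyperbolicity}

In this section we prove that orbits are the only obstruction to the hyperbolicity of the complement of a hypersurface in $\mathbb{T}$. We start with a standard lower bound for holomorphic functions.

\begin{lemma}
\label{lmin}Let $0<\eta \leq 1/8$ and $L\geq 1$. Let $\Phi $ be holomorphic near the disc $|z|\leq 1+4\eta $, with $\log |\Phi |\leq L$ on this disc and $\log |\Phi (z_{0})|\geq -L$ for some $|z_{0}|\leq 1$. Then, with an absolute constant $C$,
\begin{equation*}
\frac{1}{\eta }\int_{1+\eta }^{1+2\eta }\max_{|z|=\rho }\big(L-\log |\Phi (z)|\big)\,d\rho \leq CL\eta ^{-3}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathcal{G}\geq 0$ be the Green function of the disc of radius $1+4\eta $. By the Poisson--Jensen formula,
\begin{equation*}
L-\log |\Phi |=\psi +\sum_{a}\mathcal{G}(\cdot ,a),
\end{equation*}
where $a$ runs, with multiplicity, over the zeros of $\Phi $ in the disc $|z|<1+3\eta $, and $\psi $ is nonnegative and harmonic in that disc. Both terms are at most $2L$ at $z_{0}$. Harnack's inequality gives $\psi =O(L\eta ^{-2})$ for $|z|\leq 1+2\eta $. Each $\mathcal{G}(z_{0},a)$ is at least a constant times $\eta ^{2}$, so the sum has $O(L\eta ^{-2})$ terms. Finally $\mathcal{G}(z,a)\leq \log (3/|\rho -|a||)$ for $|z|=\rho $, and the mean of this bound over $\rho \in \lbrack 1+\eta ,1+2\eta ]$ is $O(\log (1/\eta ))$.
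\end{proof}

\begin{proposition}
\label{pbloch}Let $V\subset (\mathbb{C}^{\ast })^{N}$ be the zero set of a Laurent polynomial $H=\sum_{m\in A}c_{m}\zeta ^{m}$. Let $f_{\nu }$ be holomorphic maps from the unit disc to $V$ such that $f_{\nu }(0)\rightarrow x\in V$ and $|f_{\nu }'(0)|\rightarrow \infty $. Then $V$ contains an orbit through $x$.
\end{proposition}

\begin{proof}
We pass to subsequences freely and usually omit the index $\nu $. Implied constants do not depend on $\nu $.

Write $f=f(0)\exp g$ coordinatewise, with $g(0)=0$. Then $|g'(0)|\rightarrow \infty $. After a dilation of the variable, $g$ is defined on a disc of radius $R_{\nu }\rightarrow \infty $, and $M(r)=\max_{|z|\leq r}|g(z)|$ satisfies $M(1)=1$. The Schwarz lemma and the three circles theorem give
\begin{equation}
M(r)\geq r,\qquad M(r^{s})\geq M(r)^{s}\qquad (r,s\geq 1,\ r^{s}<R_{\nu }).  \label{ethree}
\end{equation}
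Put $y_{m}=\exp (m\cdot g)$. For nonempty $I\subset A$ let $\mathrm{Wr}_{I}$ be the Wronskian of $(y_{m})_{m\in I}$, and let
\begin{equation*}
W_{I}=\mathrm{Wr}_{I}\Big/\prod_{m\in I}y_{m}.
\end{equation*}
This is a fixed polynomial in the derivatives of $g$. It equals $1$ if $|I|=1$.

\medskip \textit{Step 1: choice of a radius.} Call $I$ \emph{large at} $r$ if
\begin{equation*}
\max_{|z|\leq r}\log |W_{I}|\geq -M(r)^{1/20}.
\end{equation*}
The family of large sets increases with $r$. Let $r_{j}=r_{0}^{80^{j}}$ for $0\leq j\leq 2^{|A|}$, where $r_{0}\rightarrow \infty $ is chosen so that the last of these radii is $R_{\nu }/2$. For some $j$ the family is the same at $r_{j}$ and at $r_{j+1}$. We may assume that it does not depend on $\nu $. Its members will be called \emph{large}, and the other nonempty subsets of $A$ \emph{small}.

For $\nu $ large there is $r\in \lbrack r_{j},2r_{j}]$ with
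\begin{equation*}
M\big(r(1+M(r)^{-1/20})\big)\leq 2M(r).
\end{equation*}
Otherwise we could iterate $r\mapsto r(1+M(r)^{-1/20})$ starting from $r_{j}$, and $M$ would at least double at each step. All the radii would then stay below $r_{j}\prod_{i\geq 0}(1+(2^{i}r_{j})^{-1/20})\leq 2r_{j}$, although $M(2r_{j})$ is finite.

Put $T=M(r)$, so that $T\geq r\rightarrow \infty $, and $\eta =T^{-1/20}/8$. Since $r_{j+1}\geq r^{40}$, (\ref{ethree}) gives $M(r_{j+1})^{1/20}\geq T^{2}$. Now replace $g(z)$ by $g(rz)$. This multiplies each $W_{I}$ by a power of $r$ lying between $1$ and $T^{O(1)}$. We obtain:

(a) $\max_{|z|\leq 1}|g|=T$, and $|g|\leq 2T$ for $|z|\leq 1+8\eta $;

(b) if $I$ is large, then $\max_{|z|\leq 1}\log |W_{I}|\geq -T^{1/20}$;

(c) if $I$ is small, then $|W_{I}|\leq T^{O(1)}\exp (-T^{2})$ for $|z|\leq 1+8\eta $.

\noindent Choose $z_{\nu }$ in the closed unit disc with $|g(z_{\nu })|=T$. We may assume that $g(z_{\nu })/T$ converges to some $v\in \mathbb{C}^{N}\backslash \{0\}$.

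\medskip \textit{Step 2: choice of a circle.} By (a) and the Cauchy estimates, each derivative of $g$ is at most $T^{O(1)}$ on $|z|\leq 1+4\eta $, and so is each $W_{I}$. Apply lemma \ref{lmin} with $L=T^{1/20}$ and sum over the large sets. We find a circle $\Gamma $ centered at $0$, of radius between $1+\eta $ and $1+2\eta $, such that
\begin{equation}
\log |W_{I}|=O(T^{1/5})\quad \text{on }\Gamma ,\text{ for every large }I.  \label{ecircle}
\end{equation}
Call a quantity \emph{negligible} if it is $O(\exp (-CT))$ for every $C>0$. On $\Gamma $ and inside it, the functions $y_{m}^{\pm 1}$ and each of their derivatives are at most $\exp O(T)$. On $\Gamma $ the same is true of $1/\mathrm{Wr}_{I}$ for large $I$, whereas $\mathrm{Wr}_{I}$ is negligible for small $I$.

\medskip \textit{Step 3: minimal small sets.} Let $I$ be a small set which is minimal for inclusion. Then $|I|\geq 2$. Let $m\in I$ and $J=I\backslash \{m\}$. We claim that
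\begin{equation}
b\cdot v=m\cdot v\quad \text{for all }b\in J,  \label{esame}
\end{equation}
and that on $\Gamma $ the function $y_{m}$ is a linear combination of the $y_{b}$, $b\in J$, with constant coefficients, up to a negligible error.

Since $\mathrm{Wr}_{J}$ has no zero on $\Gamma $, there are holomorphic functions $\gamma _{b}$ near $\Gamma $ with
\begin{equation*}
y_{m}^{(l)}=\sum_{b\in J}\gamma _{b}\,y_{b}^{(l)},\qquad 0\leq l<|J|.
\end{equation*}
Cramer's rule gives $\gamma _{b}=\pm \mathrm{Wr}_{I\backslash \{b\}}/\mathrm{Wr}_{J}$. Both sets involved are large, so by (\ref{ecircle})
\begin{equation}
\log |\gamma _{b}|=\mathrm{Re}\,\big((m-b)\cdot g\big)+O(T^{1/5})\quad \text{on }\Gamma .  \label{egamma}
\end{equation}
Differentiating the system, we see that $\sum_{b}\gamma _{b}'\,y_{b}^{(l)}$ is $0$ for $l<|J|-1$ and is $\pm \mathrm{Wr}_{I}/\mathrm{Wr}_{J}$ for $l=|J|-1$. By Cramer's rule again, each $\gamma _{b}'$ is negligible on $\Gamma $. So $\gamma _{b}$ is constant on $\Gamma $ up to a negligible error. This proves the second part of the claim.

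By (\ref{egamma}) we have $\log |\gamma _{b}|=O(T)$, so the oscillation of $\log |\gamma _{b}|$ on $\Gamma $ tends to $0$. Hence $\mathrm{Re}\,((m-b)\cdot g)$ has oscillation $O(T^{1/5})$ on $\Gamma $. Its mean is zero because $g(0)=0$. The Borel--Carath\'{e}odory inequality now gives
\begin{equation*}
(m-b)\cdot g=O(T^{1/5}/\eta )=O(T^{1/4})\quad \text{for }|z|\leq 1.
\end{equation*}
Evaluating at $z_{\nu }$ and dividing by $T$, we get (\ref{esame}).

\medskip \textit{Step 4: splitting the equation.} For each value $\lambda $ of $m\cdot v$ on $A$ put
\begin{equation*}
h_{\lambda }=\sum_{m\cdot v=\lambda }c_{m}f(0)^{m}y_{m}.
\end{equation*}
Then $\sum_{\lambda }h_{\lambda }=0$, since $f$ takes its values in $V$. Let $B\subset A$ be maximal among the sets all of whose nonempty subsets are large. If $m\notin B$, then $B\cup \{m\}$ contains a minimal small set, and this set contains $m$. By step 3 there are therefore constants $\kappa _{b}$, $b\in B$, such that
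\begin{equation*}
h_{\lambda }-\sum_{b\in B,\ b\cdot v=\lambda }\kappa _{b}\,y_{b}
\end{equation*}
is negligible on $\Gamma $ for every $\lambda $. Summing over $\lambda $, we find that $\sum_{b\in B}\kappa _{b}y_{b}$ is negligible on $\Gamma $. By the Cauchy estimates, this function and its first $|B|-1$ derivatives are negligible on the closed unit disc. Apply Cramer's rule at a point of this disc where $\log |W_{B}|\geq -T^{1/20}$, which exists by (b). It shows that all the $\kappa _{b}$ are negligible.

Hence each $h_{\lambda }$ is negligible on $\Gamma $, and therefore at $0$. In the limit,
\begin{equation}
\sum_{m\cdot v=\lambda }c_{m}x^{m}=0\quad \text{for every }\lambda .  \label{esplit}
\end{equation}
Consider the linear equations $(m-m')\cdot w=0$, one for each pair $m,m'\in A$ with $m\cdot v=m'\cdot v$. They have integer coefficients and the nonzero solution $v$. So they have a primitive solution $w\in \mathbb{Z}^{N}$. By (\ref{esplit}), $H(t^{w}x)=0$ for all $t\in \mathbb{C}^{\ast }$.
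\end{proof}

\begin{corollary}
\label{chyp}If a nonzero polynomial $G$ meets every orbit in $\mathbb{T}$, then $U=\mathbb{T}\backslash (G=0)$ is Kobayashi hyperbolic.
\end{corollary}

\begin{proof}
The manifold $U$ is isomorphic to the graph
\begin{equation*}
V=\{(z,y)\in (\mathbb{C}^{\ast })^{n+1}\ :\ y=G(z)\}.
\end{equation*}
An orbit contained in $V$ would project onto an orbit contained in $U$, so there is none. By proposition \ref{pbloch}, every point of $V$ has a neighborhood such that $|f'(0)|$ is bounded for all holomorphic discs $f$ in $V$ centered in this neighborhood. By Royden's criterion \cite{Ro}, this property is equivalent to hyperbolicity.
\end{proof}

\section{Proof of theorem \ref{t1}}

We first combine the results of the last two sections.

\begin{proposition}
\label{pglue}Suppose that there is a $K$-separating set of degree $e$. Let $e'\geq K$ be an integer with $(K+1)(e'-K+1)\geq n+1$. Then there are forms $P,Q$ with integer coefficients, of degrees $e'$ and $e$, such that
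\begin{equation*}
D=(Z_{0}\cdots Z_{n}\,P\,Q=0)
\end{equation*}
is a simple normal crossing divisor of degree $n+1+e+e'$ with Kobayashi hyperbolic complement.
\end{proposition}

\begin{proof}
Let $Q_{1}$ be the sum of the monomials of the separating set other than $1,z_{1}^{e},\dots ,z_{n}^{e}$, homogenized in degree $e$. Put
\begin{equation*}
Q=Z_{0}^{e}+\dots +Z_{n}^{e}+\varepsilon Q_{1}.
\end{equation*}
The Fermat hypersurface and the coordinate hyperplanes form a simple normal crossing divisor. This is an open condition, so it persists for a small nonzero rational $\varepsilon $. By lemma \ref{liso}, $Q(1,z)$ meets every orbit of degree at most $K$.

By lemma \ref{lgen} and Bertini's theorem, there is a nonempty Zariski open set of forms $P$ of degree $e'$ for which $P(1,z)$ meets every orbit of degree larger than $K$ and $D$ has simple normal crossings. Choose $P$ with rational coefficients in this set, and clear the denominators of $P$ and $Q$. The polynomial $G(z)=P(1,z)Q(1,z)$ meets every orbit, and $\mathbb{P}^{n}\backslash D=\mathbb{T}\backslash (G=0)$. We conclude by corollary \ref{chyp}.
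\end{proof}

Now let $n\rightarrow \infty $ and put
\begin{equation*}
\lambda =\sqrt{\frac{\log n}{\log \log n}},\qquad K=\lfloor \lambda \rfloor ,\qquad k=\left\lfloor \frac{\log n}{4\log (K+1)}\right\rfloor .
\end{equation*}
Since $\log (K+1)\sim \frac{1}{2}\log \log n$, we have $k\sim \lambda ^{2}/2$. Let $R$ be the least multiple of $2\cdot K!$ with $kR^{3}\geq 2n$. As $\log K!=o(\log n)$, we get
\begin{equation*}
R^{3}\sim \frac{2n}{k}\sim \frac{4n}{\lambda ^{2}}.
\end{equation*}
In particular $(K+1)^{k}\leq n^{1/4}\leq R$ for $n$ large. Proposition \ref{pmain} provides a $K$-separating set of degree
\begin{equation*}
e=(12K+8)R^{3}\sim \frac{48\,n}{\lambda }.
\end{equation*}
Proposition \ref{pglue} applies to every $e'\geq K+\lceil n/(K+1)\rceil $, and this bound is asymptotic to $n/\lambda $. So for $n$ large every degree $d\geq n+50\,n/\lambda $ is obtained.

For the lower bound, let $F$ be any nonzero form of degree $d$ with $1\leq d\leq n+1$. Choose $x\in \mathbb{C}^{n+1}$ with $F(x)\neq 0$ and write
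\begin{equation*}
F(x+ty)=F(x)+tF_{1}(y)+\dots +t^{d}F_{d}(y),\qquad F_{d}=F.
\end{equation*}
The case $d=1$ is clear, so let $d\geq 2$. The $d-1\leq n$ forms $F_{2},\dots ,F_{d}$ have a common zero $y\neq 0$. It is not proportional to $x$, because $F(y)=0$. Then $F(x+ty)$ vanishes for at most one $t\in \mathbb{C}$. So the complement of $(F=0)$ contains a copy of $\mathbb{C}^{\ast }$ and is not hyperbolic. This completes the proof of theorem \ref{t1}.

\begin{remark}
\label{rgen}The special form of $Q$ is essential. Suppose that $e+e'\leq n-1$, that is $d\leq 2n$, and that both $P$ and $Q$ are generic. Split the coordinates into two groups $Z',Z''$, each of size at least two. Require all the bihomogeneous parts of $P$ and $Q$ to vanish, except $P(Z',0)$ and $Q(0,Z'')$. These are $e+e'$ generic equations on a product of two projective spaces of total dimension $n-1$. One comes from each factor and the others are ample. They have a solution at which the coordinates and the two remaining parts are nonzero. The orbit $t\mapsto \lbrack Z':tZ'']$ through it avoids $D$.
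\end{remark}

\section{Proof of theorem \ref{t2}}

Let $k=\lceil \sqrt{n}\,\rceil $. We apply proposition \ref{pglue} with $K=1$, the separating set of degree $e=5k-2$ from proposition \ref{pline}, and any $e'\geq \lfloor n/2\rfloor +1$. This gives every degree
\begin{equation*}
d\geq (n+1)+(5k-2)+(\lfloor n/2\rfloor +1)=\lfloor 3n/2\rfloor +5k.
\end{equation*}
The right-hand side is at most $2n$ exactly when $5k\leq \lceil n/2\rceil $. This holds for $109\leq n\leq 121$, where $k=11$. For $k\geq 12$ it follows from $n\geq (k-1)^{2}+1\geq 10k$. Theorem \ref{t2} is proved.

\medskip

\begin{proof}[Proof of corollary \ref{cor}]
Take $F=Z_{0}\cdots Z_{n}PQ$ as in proposition \ref{pglue}. The hypersurface $(F=1)$ is an unramified covering of $\mathbb{P}^{n}\backslash D$, so it is smooth and hyperbolic. It is irreducible because $Y^{d}-F$ is, by Eisenstein's criterion at the prime $Z_{0}$. This proves (a).

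For (b), suppose that $x\in \mathcal{O}^{n+1}$ and that $F(x)$ is a unit. Then $x_{0},\dots ,x_{n}$ and $P(x)Q(x)$ are units. So $[x]$ corresponds to a point of the graph $V\subset (\mathbb{C}^{\ast })^{n+1}$ of corollary \ref{chyp} whose coordinates lie in $\mathcal{O}^{\times }$. This group is finitely generated (see \cite[Chapter 2]{Lang}). Laurent's theorem \cite{La} states that the intersection of a closed subvariety $V$ of a complex algebraic torus with a finitely generated subgroup lies in a finite union of translates of subtori contained in $V$. Our $V$ contains no orbit, so these translates are points.
\end{proof}

\end{document}
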